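\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\qv}[1]{\left\llbracket #1\right\rrbracket}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\diag}{diag}

\title{Wigner--Dyson Statistics and Eigenstate Thermalization\\ in Slowly Driven Spin Chains}
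\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a chain of $n$ spins of large but fixed dimension, driven periodically by two independent random nearest-neighbour Hamiltonians. We prove that, for sufficiently long periods, the quasi-energy levels of a typical realization have GOE local statistics as $n\to\infty$. Moreover, every Floquet eigenstate is at infinite temperature on every set of at most $n/10$ sites, up to an error exponentially small in $n$. The proof has three ingredients: (1) the rational independence of the many-body spectrum, (2) flatness and expansion of the overlap matrix between two arbitrary eigenbases after a random on-site rotation, and (3) a moment flow for random waves, driven by a Cauchy process on the dynamical phases.
\end{abstract}

\noindent{\it Keywords}: Universality, Eigenstate thermalization, Quantum unique ergodicity, Floquet systems.

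\tableofcontents

\section{Introduction}

Random matrices entered physics as a model for interacting many-body systems, and they lead to two predictions about such systems. The first, due to Wigner and sharpened in \cite{BGS}, is that the levels have the local statistics of a Gaussian ensemble. The second is the eigenstate thermalization hypothesis \cite{Deu,Sre}: each individual eigenstate gives local observables their thermal values. It is the many-body counterpart of quantum unique ergodicity \cite{RS}. Bourgade and Yau opened their work on the eigenvector moment flow \cite{BY} by noting that the first prediction had not been established for any system with genuine interactions.

Both predictions are now well understood for random matrices themselves. For Wigner matrices, local quantum unique ergodicity and Gaussian eigenvectors were obtained in \cite{BY}, and eigenstate thermalization in \cite{CES}. Universality has since been proved for band matrices \cite{YY} and for random regular graphs of fixed degree \cite{OAI,HHW}. In all these models the number of random variables is at least comparable to the dimension. A chain of $n$ spins is different: its dimension is exponential in $n$, while it has only $O(n)$ couplings.

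Periodically driven chains are the simplest setting for the many-body problem, because energy is not conserved and the thermal state is the normalized identity. D'Alessio and Rigol \cite{DR} found numerically that, when the driving period is long, the Floquet operator of an interacting chain has the statistics of the circular orthogonal ensemble and its eigenstates are at infinite temperature; see also \cite{LDM,PCPA}. The analytic results closest to this picture concern the spectral form factor. It was computed for dual-unitary circuits as $n\to\infty$ \cite{BKP}, and for random circuits as the local dimension tends to infinity \cite{CDC}. In both cases time is fixed before the limit, so the scale of the level spacing is not reached. The expansion of \cite{KLP} is based on a random phase approximation. For static random chains, the density of states and the entanglement of eigenstates were studied in \cite{KLW}. To our knowledge, neither Wigner--Dyson level statistics nor the thermalization of all eigenstates has been proved for a chain with short-range interactions and fixed local dimension.

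In this paper we prove both statements for slowly driven chains. The starting point is that the eigenvalues of a generic chain, although they depend on $O(n)$ parameters, are linearly independent over $\mathbb Q$. A long period therefore turns them into independent uniform phases. The same mechanism is familiar for quantum graphs with incommensurate bonds \cite{KS,BG}. The Floquet operator becomes a product of random diagonal matrices and of the overlap matrix between the two eigenbases.

Two difficulties remain. The first is that essentially nothing is known about the eigenvectors of an interacting Hamiltonian. We show that nothing needs to be known. For {\it any} two orthonormal bases, a random rotation of each spin makes the overlap matrix nearly flat, and makes its squared entries an expanding Markov chain.

The second difficulty is to prove universality for a fixed matrix multiplied by random phases. A spectral gap criterion for this was conjectured by Tanner \cite{Tan}, and supported by non-rigorous supersymmetric calculations \cite{GA,PW}; see \cite{MO} for mesoscopic results. We prove the version that we need by letting the phases follow independent Cauchy processes, for which the resolvent is an exact martingale. This is a form of the method of characteristics \cite{vSW,YY}. In the spirit of \cite{BY}, we then study moments along the flow. Our observables are multilinear forms evaluated on random superpositions of eigenvectors, and their second moments satisfy a closed system of differential inequalities. This system yields both thermalization and Gaussian eigenvectors.

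The eigenvalue statistics are deduced from the eigenvectors. The idea of combining Gaussian eigenvector coordinates with an exact symmetry of the model was used for regular graphs in \cite{OAI,HHW}, where the limit is identified by Dyson Brownian motion or by the loop equations of \cite{BH}. Here the two symmetries generate a unitary group. The limit is then read off from large Cauchy-distributed matrices, as in \cite{BO}.

We now define the model.

\begin{definition}\label{def:chain}
Let $\cN=q^n$. A random chain is the operator $H=\sum_{j=1}^{n-1}h_j$ on $(\C^q)^{\otimes n}$, where $h_j$ acts on the sites $j,j+1$ and the $h_j$ are independent GOE matrices of size $q^2$. Given two independent random chains $H,H'$ and $\tau>0$, the Floquet operator is
$$
U_\tau=e^{-\ii\tau H'}e^{-\ii\tau H}.
$$
\end{definition}

For a unitary matrix $U$ of size $\cN$ with eigenvalues $e^{\ii\theta_a}$, let $\Xi_E(U)$ be the configuration of points $\frac{\cN}{2\pi}(\theta_a+2\pi j-E)$, $1\le a\le\cN$, $j\in\mathbb Z$. A {\it local statistic} is a real function $F$ of point configurations which is continuous for the vague topology and satisfies $|F(\Xi)|\le C(1+\Xi([-C,C]))^C$ for some $C$. We write
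$$
\overline F(U)=\frac1{2\pi}\int_0^{2\pi}F(\Xi_E(U))\,\rd E .
$$
This is an average along the spectrum of one matrix. We denote by $\Sine$ the bulk limit of the GOE, normalized to have unit density.

\begin{theorem}[Wigner--Dyson statistics]\label{thm:levels}
There is an absolute constant $q_0$ such that the following holds for every fixed $q\ge q_0$. For any local statistic $F$ and any $\kappa>0$,
$$
\lim_{n\to\infty}\limsup_{\tau\to\infty}\ \P\left(\left|\overline F(U_\tau)-\E F(\Sine)\right|\ge\kappa\right)=0 .
$$
\end{theorem}

All correlation functions are covered. Taking $F(\Xi)=\sum_if(x_i)O(x_{i+1}-x_i)$, where the $x_i$ are the ordered points, $f\in C_c(\R)$ and $\int f=1$, we obtain the spacing law.

\begin{corollary}[Level spacings]
Let $q\ge q_0$, let $\theta_1\le\dots\le\theta_\cN$ be the eigenphases of $U_\tau$ in $[0,2\pi)$, and let $\theta_{\cN+1}=\theta_1+2\pi$. Let $p_1$ be the Gaudin--Mehta spacing density of the GOE. For any $O\in C_c(\R)$, as $\tau\to\infty$ and then $n\to\infty$,
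$$
\frac1\cN\sum_{a=1}^{\cN}O\Big(\frac{\cN}{2\pi}(\theta_{a+1}-\theta_a)\Big)\longrightarrow\int O(x)p_1(x)\,\rd x\qquad\text{in probability.}
$$
\end{corollary}

For a unit vector $\psi$ and a set $J$ of sites, let $\rho_J(\psi)$ be the reduced density matrix of $\psi$ on $J$. We say that $U$ {\it thermalizes} if every unit eigenvector $\psi$ of $U$ satisfies, in trace norm,
\begin{equation}\label{eq:thermal}
\big\|\rho_J(\psi)-q^{-|J|}\,\mathrm{Id}\big\|_1<2q^{-n/10}\qquad\text{for all } J\text{ with }|J|\le n/10 .
\end{equation}

\begin{theorem}[Eigenstate thermalization]\label{thm:eth}
There is an absolute constant $c>0$ such that, for fixed $q\ge q_0$ and large enough $n$,
$$
\liminf_{\tau\to\infty}\ \P(U_\tau\text{ thermalizes})\ge1-\cN^{-c}.
$$
\end{theorem}

This is the strong form of the hypothesis: there is no exceptional eigenstate. It also shows that every eigenstate has almost maximal entanglement entropy on every such set $J$.

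The Gaussian law of the couplings plays a small role. Both theorems are consequences of the following one, in which the Hamiltonians are deterministic and arbitrary. For example, they may be strongly disordered.

\begin{theorem}\label{thm:general}
Fix $q\ge q_0$. For each $n$, let $H,H'$ be real symmetric operators on $(\C^q)^{\otimes n}$ whose $2\cN$ eigenvalues are linearly independent over $\mathbb Q$. Let $u=u_1\otimes\dots\otimes u_n$, with independent Haar distributed $u_j\in\mathrm O(q)$, and let $U_\tau=e^{-\ii\tau\,uH'u^T}e^{-\ii\tau H}$. For large $n$, the following holds for all $u$ outside a set of measure at most $\cN^{-c}$.
\begin{enumerate}
\item[(i)] For any local statistic $F$ and any $\kappa>0$, the set of $\tau>0$ with $|\overline F(U_\tau)-\E F(\Sine)|\ge\kappa$ has upper density $o(1)$ as $n\to\infty$, uniformly in $H,H'$ and $u$.
\item[(ii)] The set of $\tau>0$ for which $U_\tau$ does not thermalize has upper density at most $\cN^{-1}$.
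\end{enumerate}
\end{theorem}

These results have two limitations. The period tends to infinity before $n$ does, and our proof gives no useful bound on how long it must be. The case of a fixed period and the case of a time-independent Hamiltonian are not treated. In addition, the constant $q_0$ from our proof is very large. It does not depend on $n$, so by grouping spins the theorems apply to spin-$\frac12$ chains with interactions of bounded range. They do not cover nearest-neighbour spin-$\frac12$ chains.

In Section 2 we state a universality theorem for matrices with random phases and introduce the Cauchy flow. Section 3 contains the local law and Section 4 the moment flow. We apply them to eigenvectors in Section 5 and to eigenvalues in Section 6. In Section 7 we return to spin chains and prove the main results.

\section{Cauchy Phase Flow}

\subsection{Random phases}

In Sections 2 to 6, $N$ is the size of a matrix; later it will be $2\cN$. We set $\e=1/100$ and $g=N^{-\e}$.

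\begin{definition}\label{def:adm}
A real symmetric orthogonal $N\times N$ matrix $S$ is admissible if the stochastic matrix $P=(S_{xy}^2)$ satisfies
$$
\max_{x,y}P_{xy}\le N^{-1+\e},\qquad \langle f,(1-P)f\rangle\ge g\|f\|^2\quad\text{whenever }\sum_xf_x=0 .
$$
\end{definition}

\begin{theorem}\label{thm:phases}
Let $U=SD$, where $S$ is admissible and $D=\diag(d_x)$ has independent entries, uniform on the unit circle. The following hold uniformly in $S$.
\begin{enumerate}
\item[(i)] For any local statistic $F$, $\E|\overline F(U)-\E F(\Sine)|\to0$ as $N\to\infty$.
\item[(ii)] Fix $L>0$. For large $N$ and any deterministic $A$ with $\tr A=0$ and $\|A\|\le1$, with probability at least $1-N^{-L}$ all unit eigenvectors $u$ of $U$ satisfy $|\langle u,Au\rangle|<N^{-1/5}$.
\end{enumerate}
\end{theorem}

An event holds with {\it overwhelming probability} if its complement has probability at most $N^{-L}$ for every $L$ and large $N$. We write $X\prec Y$ if, for every $a>0$, $|X|\le N^aY$ with overwhelming probability. Both notions are uniform in all indices and in the time parameter below. The symbol $\avg$ denotes the uniform average over indices in $\{1,\dots,N\}$. Constants may depend on fixed exponents and on the orders of moments.

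The law of $U$ is invariant under multiplication by a phase, so we work near the point $1$ of the unit circle. Our time parameter is $s\in[0,1)$, and
$$
r=\sqrt s,\qquad\eta=1-s,\qquad K=N\eta,\qquad R=(S-rD)^{-1}=(1-rU)^{-1}S .
$$
The matrix $R$ is symmetric and $\|R\|\le2/\eta$. Since $(1-rU)^{-1}=RS=1+rRD$, the Ward identity reads
\begin{equation}\label{eq:ward}
\mathsf C:=\eta RR^*=1+rRD+(rRD)^*,\qquad\text{so that}\qquad\sum_y|R_{xy}|^2=\frac{1+2r\Re(d_xR_{xx})}{\eta}.
\end{equation}

The antiunitary involution $\Theta\psi=S\overline\psi$ satisfies $\Theta U\Theta=U^{-1}$. It therefore preserves each eigenspace of $U$. We choose an orthonormal eigenbasis with
$$
Uu_a=e^{\ii\theta_a}u_a,\qquad\theta_a\in(-\pi,\pi],\qquad\Theta u_a=u_a .
$$
Then $\Theta\mathsf C\Theta=\mathsf C$ and $\mathsf Cu_a=c_au_a$, where
\begin{equation}\label{eq:ca}
c_a=\frac{\eta}{|1-re^{\ii\theta_a}|^2}\le\frac4\eta,\qquad\text{and}\qquad c_a\ge\frac1{2\eta}\quad\text{if }|\theta_a|\le\eta .
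\end{equation}

\subsection{The generator}

For $\vartheta\in(-\pi,\pi]$ let $\xi=e^{\ii\vartheta}-1$ and $\nu(\rd\vartheta)=\rd\vartheta/(4\pi\sin^2(\vartheta/2))$, so that $|\xi|^2\nu(\rd\vartheta)=\rd\vartheta/\pi$. Let $\Delta_k\Phi$ be the change of a function $\Phi(s,D)$ when $d_k$ is replaced by $d_ke^{\ii\vartheta}$. Define
$$
\mathcal L\Phi=\sum_k\mathrm{p.v.}\!\int\Delta_k\Phi\,\rd\nu,\qquad\cA=\partial_s+\frac1{2s}\mathcal L,\qquad\qv{f}=\frac1{2s}\sum_k\int f_k\,\rd\nu .
$$
The operator $\mathcal L$ generates independent Cauchy processes on the circle. It multiplies $\prod d_k^{n_k}$ by $-\sum|n_k|$. We will not need the processes themselves, only two identities for smooth functions:
\begin{align}
\frac{\rd}{\rd s}\E\Phi&=\E\cA\Phi,\label{eq:dynkin}\\
\cA\Psi(Z)&=\Psi'(Z)\cA Z+\qv{\Psi(Z+\Delta Z)-\Psi(Z)-\Psi'(Z)\Delta Z}.\label{eq:chain}
\end{align}
The first holds because $\E\mathcal L\Phi=0$. In the second, $Z$ is vector valued and $\Psi'$ is the real derivative.

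\begin{lemma}\label{lem:jump}
We have $\cA R=0$ and $\cA\mathsf C=0$. With $v=Re_k$ and $\gamma_k=rd_k\xi/(1-rd_k\xi R_{kk})$,
\begin{equation}\label{eq:jump}
\Delta_kR=\gamma_kvv^T,\qquad\Delta_k\mathsf C=\gamma_kv(\Theta v)^*+\overline\gamma_k(\Theta v)v^*.
\end{equation}
Moreover $|\gamma_k|\le5r|\xi|/\eta$ and $\int\gamma_k^2\,\rd\nu=0$. If $|R_{kk}|\le\Lambda\le1/4$, then $|\gamma_k|\le2r|\xi|$ and
$$
\frac1{2s}\int|\gamma_k|^2\rd\nu=1+W_k,\qquad|W_k|\le C\Lambda .
$$
\end{lemma}

\begin{proof}
In $R=\sum_jr^j(SD)^jS$, the $j$th term is homogeneous of degree $j$ in the $d_k$. Hence $(r\partial_r+\mathcal L)R=0$, which is $\cA R=0$. The formula for $\Delta_kR$ is the rank one resolvent identity. The statements on $\mathsf C$ follow from $\mathsf C=RS+(RS)^*-1$ and $v^TS=(\Theta v)^*$.

With $w=rd_k\xi$ we have $\gamma_k=w(1+w(R+\Delta_kR)_{kk})$, which gives the general bound. The denominator of $\gamma_k$ is a ratio of determinants of matrices $S-rD'$. As a function of $e^{\ii\vartheta}$, it has no zero in the closed unit disk. Since $\xi^2/|\xi|^2=-e^{\ii\vartheta}$, the function $\gamma_k^2/|\xi|^2$ extends holomorphically to the disk and vanishes at $0$, so its mean is zero. The last claims follow from $\int|\xi|^2\rd\nu=2$.
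\end{proof}

We write $W=\diag(W_k)$. We will use Gronwall's inequality in two forms. All functions below are smooth for $s>0$ and continuous at $s=0$.

\begin{lemma}\label{lem:gron}
Let $1-s_*\ge N^{-1}$, and let $\alpha,b\ge0$ be deterministic functions on $[0,s_*]$.
\begin{enumerate}
\item[(a)] Suppose that $\Phi\ge0$, and that $\cA\Phi\le\alpha\Phi+b$ at all points where $\Phi\le1$. Then
$$
\P(\Phi(s_*)\ge1/2)\le2\Big(\E\Phi(0)+\int_0^{s_*}b\Big)\exp\int_0^{s_*}\alpha .
$$
\item[(b)] Let $Z$ take values in a Hilbert space, with $\|Z\|$, $\|\cA Z\|$ and $\|\Delta_kZ\|/(r|\xi|)$ bounded by $N^C$. Let $\sigma\ge N^{-1}$ and $\|Z(0)\|\le\sigma$. Suppose that at each time, with overwhelming probability,
$$
\Re\langle Z,\cA Z\rangle\le\alpha\|Z\|^2+\frac\sigma\eta\|Z\|,\qquad\sup_{k,\vartheta}\|\Delta_kZ\|\le\sigma,\qquad\qv{\|\Delta Z\|^2}\le\frac{\sigma^2}\eta .
$$
Then $\|Z(s)\|\prec\sigma\exp\int_0^s\alpha$ for $s\le s_*$.
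\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\chi$ be smooth, concave and nondecreasing, with $\chi(y)=y$ on $[0,1/2]$ and $\chi$ constant on $[1,\infty)$. By \eqref{eq:chain}, $\cA\chi(\Phi)\le\chi'(\Phi)\cA\Phi\le\alpha\chi(\Phi)+b$ everywhere. Now use \eqref{eq:dynkin} and Markov's inequality.

(b) Let $y^{2p}=\E\|Z\|^{2p}+\sigma^{2p}$. The bracket in \eqref{eq:chain} for $\|Z\|^{2p}$ is at most $C\sigma^2\eta^{-1}(\|Z\|^{2p-2}+\sigma^{2p-2})$. The exceptional event contributes less than $\sigma^{2p}$ to \eqref{eq:dynkin}. By H\"older's inequality, $y'\le\alpha y+C\sigma/\eta$. Since $\int\rd s/\eta\le\log N$ and $p$ is arbitrary, the claim follows.
\end{proof}

\section{Local Law}

Let $B=(|R_{xy}|^2)$. By Lemma \ref{lem:jump}, $\cA B=B(1+W)B$. Dropping $W$ gives the classical approximation
$$
B_0=P(1-sP)^{-1},\qquad\partial_sB_0=B_0^2,\qquad B_0(0)=B(0)=P .
$$
Let $\Pi$ be the orthogonal projection on constant vectors, $Q=1-\Pi$, and
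$$
\hat\eta=\eta+sg\in[g,1],\qquad\Lambda_0^2=K^{-1}+N^{-1+2\e}.
$$
By the gap condition,
\begin{equation}\label{eq:B0}
B_0=\frac\Pi\eta+B_\perp,\qquad B_\perp=QB_0Q,\qquad-1\le B_\perp\le\frac{1-g}{\hat\eta}=-\partial_s\log\hat\eta .
\end{equation}
The entries of $B_0$ are nonnegative and its row sums are $1/\eta$. The rows of $P$ have squared norm at most $N^{-1+\e}$, and $B_0=P+sP^2+s^2PB_0P$. Therefore $(B_0)_{xy}\le3\Lambda_0^2$.

\begin{proposition}\label{prop:local}
Fix $\delta\in(0,1/2]$. For $N^{-1+\delta}\le\eta\le1$,
$$
\max_{x,y}|R_{xy}|\prec\Lambda_0,\qquad\|B-B_0\|\prec N^{-\delta/8}\eta^{-1}.
$$
\end{proposition}

\begin{proof}
{\it First step: the functional.} Fix $a\in(0,\delta/8]$ and an integer $p\ge2$. Set
$$
\Lambda=N^a\Lambda_0,\qquad\Upsilon=\frac{N^{-a}}\eta\Big(\frac g{\hat\eta}\Big)^2,\qquad X=B-B_0,\qquad Z=\frac{QXQ}\Upsilon,
$$
and
$$
Y=\sum_{x,y}B_{xy}^p,\qquad\Phi=\Lambda^{-2p}Y+\tr Z^{2p}.
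$$
We first note that
\begin{equation}\label{eq:omega}
\omega:=\frac{K\Lambda^4}{(\eta\Upsilon)^2}=N^{6a}K\Lambda_0^4\Big(\frac{\hat\eta}g\Big)^4\le CN^{-2a}.
\end{equation}
Indeed, if $\eta\le N^{-2\e}$ then $\Lambda_0^2\le2/K$ and $\hat\eta\le2g$, so $\omega\le CN^{6a-\delta}$. Otherwise $\Lambda_0^2\le2N^{-1+2\e}$, so $\omega\le CN^{6a-1+8\e}$. Since $K\Lambda^2\ge1$ and $\eta\Upsilon\le1$, we deduce
$$
\Lambda\le\frac{\Lambda}{\eta\Upsilon}\le CN^{-a}.
$$

From now on suppose that $\Phi\le1$. Then $|R_{xy}|\le\Lambda$ and $\|QXQ\|\le\Upsilon$. By \eqref{eq:ward}, the row sums of $B$ are $(1+O(\Lambda))/\eta$, so $\|X\Pi\|\le2\Lambda/\eta$. Hence
\begin{equation}\label{eq:X}
\|X\|\le C\Upsilon\le\frac{CN^{-a}}\eta,\qquad\|X\|_{\ell^p\to\ell^p}\le\frac{CN^{-2a/p}}\eta .
\end{equation}
The second bound follows from the first and from $\|X\|_{\ell^\infty\to\ell^\infty}\le3/\eta$ by Riesz--Thorin interpolation.

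{\it Second step: the entries.} By \eqref{eq:chain} and Lemma \ref{lem:jump},
$$
\cA Y\le C\sum_{x,y}B_{xy}^{p-1}(B^2)_{xy}+C\sum_{x,y,k}B_{xk}^pB_{ky}^p .
$$
The last sum is at most $C\Lambda^2Y/\eta$. In the first, write $B^2=B_0B+XB$. H\"older's inequality in $x$ shows that $XB$ contributes at most $\|X\|_{\ell^p\to\ell^p}Y$. Also $(B_0B)_{xy}\le C\Lambda_0^2/\eta$, and
$$
B_{xy}^{p-1}\Lambda_0^2\le N^{-a}B_{xy}^p+N^{ap}\Lambda_0^{2p}.
$$
Since $\Lambda$ increases with $s$, we obtain
\begin{equation}\label{eq:Yflow}
\cA(\Lambda^{-2p}Y)\le\frac C\eta\Big(N^{-a/p}\Lambda^{-2p}Y+N^{2-ap}\Big).
\end{equation}

{\it Third step: the operator norm.} Since $Q$ commutes with $B_0$,
$$
\cA Z=B_\perp Z+ZB_\perp-(\partial_s\log\Upsilon)Z+\mathcal E,\qquad\mathcal E=\Upsilon^{-1}Q(X^2+BWB)Q .
$$
By \eqref{eq:X}, $\|\mathcal E\|\le C\Upsilon+C\Lambda/(\eta^2\Upsilon)\le CN^{-a}/\eta$. By \eqref{eq:B0}, $\partial_s\log\Upsilon\ge2B_\perp$. So the first three terms give a nonpositive contribution to $\tr(Z^{2p-1}\cA Z)$.

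For the jumps, let $v=Re_k$ and let $b$ be the vector with entries $|v_x|^2$. Then
$$
\Delta_kB=2\Re\big(\gamma_k\diag(v)\overline R\diag(v)\big)+|\gamma_k|^2bb^T ,
$$
where the real part is taken entrywise. Thus $\|\Delta_kB\|\le C|\gamma_k|\Lambda^2/\eta$, that is $\|\Delta_kZ\|\le C|\gamma_k|(\omega/K)^{1/2}$. By \eqref{eq:omega}, $\qv{\|\Delta Z\|^j}\le CN^{-aj}/\eta$ for $2\le j\le2p$. We expand $\tr(Z+\Delta Z)^{2p}$ and use H\"older's inequality for Schatten norms. This gives
\begin{equation}\label{eq:Zflow}
\cA\tr Z^{2p}\le\frac C\eta\sum_{j=1}^{2p}N^{-aj}\tr|Z|^{2p-j}\le\frac{CN^{-a/2}}\eta\big(\tr Z^{2p}+N^{1-ap}\big).
\end{equation}

{\it Fourth step: conclusion.} We have $\Phi(0)\le N^{2-2ap}$. By \eqref{eq:Yflow}, \eqref{eq:Zflow} and Lemma \ref{lem:gron}(a),
$$
\P(\Phi(s)\ge1/2)\le CN^{2-ap}\log N .
$$
Since $p$ is arbitrary, $|R_{xy}|\le N^a\Lambda_0$ and \eqref{eq:X} hold with overwhelming probability. Take $a$ arbitrarily small for the first claim, and $a=\delta/8$ for the second.
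\end{proof}

In particular, for $N^{-1+\delta}\le\eta\le N^{-2\e}$,
\begin{equation}\label{eq:local}
\max_{x,y}|R_{xy}|\prec K^{-1/2},\qquad\|\eta B-\Pi\|\prec N^{-\e}+N^{-\delta/8}.
\end{equation}

\section{Wave Moment Flow}

\subsection{Waves and patterns}

Given $D$, a {\it wave} is the Gaussian vector $\phi=\sum_a\sqrt{c_a}\,\zeta_au_a$, where the $\zeta_a$ are independent standard real Gaussians. It takes values in the real space $\{\psi:\Theta\psi=\psi\}$, and $\E_\phi\phi\phi^*=\mathsf C$. The {\it site vectors} at $k$ are
$$
v_k=\sqrt K\,Re_k\qquad\text{and}\qquad\Theta v_k .
$$
By \eqref{eq:ward},
\begin{equation}\label{eq:iso}
\avg_kv_kv_k^*=\avg_k(\Theta v_k)(\Theta v_k)^*=\mathsf C .
\end{equation}

Let $T$ be a deterministic complex $m$-linear form on $\C^N$. A {\it pattern} $\pi$ is a partition of its $m$ slots in which each block is declared to be either a wave block or a site block. We fill the slots as follows. All slots of a wave block receive the same wave, and different blocks receive independent waves. The $i$th site block has an index $k_i$, and each of its slots receives $v_{k_i}$ or $\Theta v_{k_i}$. Let $Z$ be the resulting value of $T$, and set
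$$
M_\pi=\avg_{k_1,k_2,\dots}\ \sum\E_\phi|Z|^2 ,
$$
where the sum is over the two choices in each site slot.

Let $n(\pi)$ be the number of site slots, and let $c(\pi)$ be $n(\pi)$ minus the number of site blocks. By \eqref{eq:iso}, turning a site block of size one into a wave block divides $M_\pi$ by $2$. It does not change $c(\pi)$. We call $\pi$ {\it reduced} if it has no site block of size one, and define
$$
\cM=\sum_{\pi\text{ reduced}}K^{-\beta c(\pi)}M_\pi,\qquad\beta=\frac1{4m}.
$$
For every pattern, reduced or not, we then have
\begin{equation}\label{eq:dom}
M_\pi\le2^mK^{\beta c(\pi)}\cM .
\end{equation}
If $\pi_0$ consists of $m$ wave blocks of size one and $w_a=\sqrt Nu_a$, then \eqref{eq:ca} gives
\begin{equation}\label{eq:window}
\cM\ge M_{\pi_0}=\sum_{a_1,\dots,a_m}|T(w_{a_1},\dots,w_{a_m})|^2\prod_i\frac{c_{a_i}}N\ge(2K)^{-m}\sum_{|\theta_{a_i}|\le\eta}|T(w_{a_1},\dots,w_{a_m})|^2 .
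\end{equation}

\subsection{Propagation to small scales}

The next proposition says that a form which is small on a spectral window stays small on much narrower windows, with no loss.

\begin{proposition}\label{prop:flow}
Fix $m$, $\delta\in(0,1/2]$ and $L>0$, and suppose that $T$ has norm at most $N^C$. If $N^{-1+\delta}\le1-s_2\le1-s_1\le N^{-2\e}$, then for large $N$
$$
\E\cM(s_2)\le2\,\E\cM(s_1)+N^{-L}.
$$
\end{proposition}

\begin{proof}
{\it First step: expansion of a jump.} By Lemma \ref{lem:jump}, $\cA\mathsf C=0$, $\cA v_k=-v_k/(2\eta)$, and
$$
\Delta_lv_k=\gamma_lR_{lk}v_l,\qquad\Delta_l\Theta v_k=\overline{\gamma_lR_{lk}}\,\Theta v_l .
$$
As a tensor on the real space of waves, the covariance changes by
$$
\Delta_l\mathsf C=K^{-1}\big(\gamma_l\,v_l\otimes v_l+\overline\gamma_l\,\Theta v_l\otimes\Theta v_l\big).
$$
For a polynomial in Gaussian vectors, changing the covariance by $\Delta_l\mathsf C$ amounts to applying $\exp(\frac12\Delta_l\mathsf C\cdot\nabla^2)$ in each vector before taking the expectation. The series is finite.

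Fix a reduced pattern $\pi$. The jump of $\E_\phi[Z\overline Z]$ at $l$ is therefore a bounded number of terms, each produced by operations of two kinds.
\begin{itemize}
\item A {\it site hit} replaces one site vector at $k_i$, in $Z$ or in $\overline Z$, by a site vector at $l$. It carries the factor $\gamma_lR_{lk_i}$ or its conjugate.
\item A {\it wave hit} replaces two occurrences of one wave, in $Z$ or $\overline Z$, by site vectors at $l$. It carries the factor $\gamma_l/K$ or its conjugate.
\end{itemize}
Each term is a coefficient times $\E_\phi[Z'\overline{Z''}]$. Here $Z'$ and $Z''$ are values of $T$ for patterns $\pi'$ and $\pi''$, in which the replaced slots form a new site block with index $l$. They do not depend on $\vartheta$. By \eqref{eq:chain}, $\cA M_\pi$ equals $-n(\pi)M_\pi/\eta$ plus the bracket of the terms with at least two hits.

Fix a small $a>0$. We work on the event where $|R_{xy}|\le N^aK^{-1/2}$ and $\|\eta B-\Pi\|=o(1)$, which has overwhelming probability by \eqref{eq:local}. Consider a term with $j_1$ site hits and $j_2$ wave hits, $j_1+j_2\ge2$. We use $\sum_l=(K/\eta)\avg_l$ and the Cauchy--Schwarz inequality in the waves and in all the indices. The contribution of the term to $\cA M_\pi$ is then at most
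\begin{equation}\label{eq:term}
\frac{CN^{2ma}}\eta\,K^{1-j_1/2-j_2}\,(M_{\pi'}M_{\pi''})^{1/2}.
\end{equation}

{\it Second step: small terms.} Unless $(j_1,j_2)=(2,0)$, the power of $K$ in \eqref{eq:term} is at most $-1/2$. By \eqref{eq:dom} and $\beta m=1/4$, such a term is at most $CN^{2ma}K^{-1/4}\cM/\eta$.

{\it Third step: two site hits.} The terms containing $\gamma_l^2$ or $\overline\gamma_l^2$ integrate to zero, by Lemma \ref{lem:jump}. For the terms containing $|\gamma_l|^2$ there are three cases. Recall that all site blocks of $\pi$ have size at least two.

If one hit is in $Z$ and the other in $\overline Z$, then each of $\pi',\pi''$ is obtained by splitting one slot off a site block. So $c(\pi')=c(\pi'')=c(\pi)-1$.

Suppose that both hits are in the same factor, say $Z$, and that they do not exhaust a block of size two. Then $\pi''=\pi$. Removing the two slots lowers $c$ by two and the new block raises it by one, so $c(\pi')=c(\pi)-1$. In these two cases, \eqref{eq:term} and \eqref{eq:dom} give the bound $CN^{2ma}K^{\beta c(\pi)-\beta/2}\cM/\eta$.

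In the last case the hits exhaust a block of size two, which contains $v_k$ and $\Theta v_k$. Fix everything else and call $z_k$ the value of $Z$. Together with its complex conjugate, this term is
$$
2\Re\avg_k\overline z_k\big(B(1+W)z\big)_k\le\frac2\eta\Big(\big|\avg_kz_k\big|^2+o(1)\avg_k|z_k|^2\Big).
$$
By \eqref{eq:iso}, $\avg_kz_k$ is the expectation of $Z$ when both slots receive the same new wave. By Jensen's inequality, the first part contributes at most $CM_{\pi'}/\eta$, where $\pi'$ is $\pi$ with this block turned into a wave block. Again $c(\pi')=c(\pi)-1$. The second part contributes $o(1)M_\pi/\eta$, and it occurs only if $n(\pi)\ge2$.

{\it Fourth step: conclusion.} Differentiating the weight $K^{-\beta c(\pi)}$ produces the rate $\beta c(\pi)/\eta\le n(\pi)/(4\eta)$. This rate and the $o(1)/\eta$ above are absorbed by $-n(\pi)/\eta$. Summing over $\pi$, we find that with overwhelming probability
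$$
\cA\cM\le\frac{CN^{2ma}K^{-\beta/2}}\eta\,\cM .
$$
For all $D$, $|\cA\cM|$ is bounded by a fixed power of $N$. Choose $a<\beta\delta/(8m)$. The rate above then has integral $o(1)$, and the proposition follows from \eqref{eq:dynkin}.
\end{proof}

\section{Eigenvectors}

\subsection{Quantum unique ergodicity}

We need an initial estimate at a large scale, where powers of $1/\eta$ are affordable.

\begin{lemma}\label{lem:init}
Let $\|A\|\le1$ and $\eta\ge N^{-1/4}$. Then $(R^TAR)_{kl}\prec1$. If moreover $\tr A=0$, then
$$
N^{-1}\tr A\mathsf C\prec N^{-3/8},\qquad(R^*AR)_{kl}\prec N^{3\e}.
$$
\end{lemma}

\begin{proof}
Let $\Lambda=\max|R_{xy}|$. By Proposition \ref{prop:local} with $\delta=1/2$,
$$
\Lambda\prec N^{-3/8},\qquad N\Lambda^2\prec N^{2\e}/\eta,\qquad\|X\|\prec N^{-1/16}/\eta,\qquad\text{where }X=B-B_0 .
$$
Let $G$ be $R^TAR$ or $R^*AR$. By \eqref{eq:ward}, with overwhelming probability its entries are $O(1/\eta)$, and its rows and columns have norm $O(\eta^{-3/2})$. By \eqref{eq:jump},
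$$
|\Delta_xG_{kl}|\le C|\gamma_x|\big(\Lambda|G_{xl}|+\Lambda|G_{kx}|+\Lambda^2/\eta\big).
$$
Therefore
\begin{equation}\label{eq:Gjump}
|\Delta_xG_{kl}|\prec N^{-1/8},\qquad\qv{|\Delta G_{kl}|^2}\prec\frac{\Lambda^2}{\eta^3}+\frac{N\Lambda^4}{\eta^2}\prec\frac{N^{-1/4}}\eta .
\end{equation}
Since $\int\gamma_x^2\rd\nu=0$, we have $\cA(R^TAR)=0$. Lemma \ref{lem:gron}(b) with $\sigma=1$ gives the first claim.

Now let $\tr A=0$, $G=R^*AR$ and $\mu=N^{-1}\tr A\mathsf C$. Then $\mu(0)=0$, $\cA\mu=0$, and $|\Delta_x\mu|\le C|\gamma_x|/K$ with overwhelming probability. Lemma \ref{lem:gron}(b) with $\sigma=CN^{-3/8}$ gives the second claim.

For the third, \eqref{eq:chain} yields
\begin{equation}\label{eq:Gdrift}
\cA G_{kl}=\sum_x(1+W_x)\overline R_{xk}G_{xx}R_{xl}.
\end{equation}
Let $f=N^{-1/2}(G_{kk})_k$. Then $\cA f=B(1+W)f$ and $\|\Pi f\|=|\mu|/\eta\prec N^{-1/8}$. Moreover
$$
\cA Qf=B_\perp Qf+QXf+QBWf,\qquad\|BWf\|\prec\Lambda/\eta^2\prec N^{-1/8}/\eta .
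$$
By \eqref{eq:B0} and \eqref{eq:Gjump}, Lemma \ref{lem:gron}(b) applies to $Qf$ with $\sigma=1$ and $\alpha=-\partial_s\log\hat\eta+N^{-1/20}/\eta$. It gives $\|f\|\prec1/g=N^\e$. Then \eqref{eq:Gdrift} is at most $CN\Lambda^2\|f\|\prec N^{3\e}/\eta$. A last application of Lemma \ref{lem:gron}(b), to $G_{kl}$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phases}(ii)]
Consider the bilinear form $T_A(\psi,\psi')=N^{-1}\langle\Theta\psi,A\psi'\rangle=N^{-1}\psi^TSA\psi'$, at the time $s_1$ for which $\eta=N^{-1/4}$. By Lemma \ref{lem:init},
$$
T_A(v_k,v_l)=\eta(R^TSAR)_{kl}\prec N^{-1/4},\qquad T_A(\Theta v_k,v_l)=\eta(R^*AR)_{kl}\prec N^{-1/4+3\e}.
$$
The two other combinations of site vectors obey the same bounds, because $T_A(\Theta\psi,\Theta\psi')$ is the conjugate of $T_{\Theta A\Theta}(\psi,\psi')$.

Suppose next that at least one argument is a wave. Given $D$, the value of $T_A$ is a Gaussian polynomial of degree at most two. Its mean is $0$ or $N^{-1}\tr A\mathsf C$. Its variance is $O(1/K)$ with overwhelming probability, since $\|\mathsf C\|\le4/\eta$, $\tr\mathsf C\le2N$ and $\|v_k\|^2\le2N$. Hence each of its $L^p$ norms is $\prec N^{-3/8}$.

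Apply this to the $2j$-linear form $T=T_A^{\otimes j}$. By H\"older's inequality, $\E\cM(s_1)\le N^{2j(-1/4+4\e)}$ for large $N$. We use Proposition \ref{prop:flow} with $K=N^{1/200}$ at time $s_2$, and then \eqref{eq:window}. As $T_A(w_a,w_b)=\langle u_a,Au_b\rangle$, we get
$$
\E\Big(\sum_{|\theta_a|,|\theta_b|\le\eta}|\langle u_a,Au_b\rangle|^2\Big)^j\le CK^{2j}N^{2j(-1/4+4\e)}=CN^{-0.41j}.
$$
Since $j$ is arbitrary, with overwhelming probability the compression of $A$ to this spectral window has norm less than $N^{-1/5}$. By rotation invariance the same is true for any window of this length, and $N$ of them cover the circle.
\end{proof}

\subsection{Asymptotic normality}

Choose square roots of the $d_x$ and set
$$
y_a(x)=d_x^{1/2}e^{-\ii\theta_a/2}\,w_a(x).
$$
These numbers are real. Indeed $Su_a=\overline u_a$, so the eigenvalue equation reads $Du_a=e^{\ii\theta_a}\overline u_a$.

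\begin{proposition}\label{prop:gauss}
For every even $m$ there is $c_m>0$ such that, with probability at least $1-N^{-c_m}$,
$$
\Big|\avg_x\prod_{i=1}^my_{a_i}(x)-\E\prod_{i=1}^m\zeta_{a_i}\Big|\le N^{-c_m}\qquad\text{whenever all }|\theta_{a_i}|\le N^{-1+c_m}.
$$
Here the $\zeta_a$ are independent standard Gaussians.
\end{proposition}

\begin{proof}
Let
$$
T(\psi_1,\dots,\psi_m)=\avg_x\prod_{i\le m/2}\psi_i(x)\prod_{i>m/2}(S\psi_i)(x)-\sum_{\text{pairings}}\ \prod_{\{i,j\}}\avg_x\psi_i(x)(S\psi_j)(x).
$$
We estimate $\cM$ at the time $s_1$ for which $K=N^{1/m}$.

By \eqref{eq:local}, the entries of $v_k$ are $\prec1$. So are those of $Sv_k=\sqrt K(e_k+rDRe_k)$, except for one entry of size $O(\sqrt K)$. The vectors $\Theta v_k$ and $S\Theta v_k$ are the conjugates of these two. For a wave, $S\phi=\overline\phi$ and $\E_\phi|\phi(x)|^2=\mathsf C_{xx}\prec1$. Since $K^{m/2}\le N$, H\"older's inequality gives $M_\pi\prec1$ for every pattern. So the reduced patterns with a site block contribute $\prec K^{-\beta}$ to $\cM$.

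Consider a pattern with only wave blocks. We have $\E_\phi\phi\phi^*=\mathsf C$. Also, using $RS=1+rRD$ and $SR=1+rDR$,
$$
\E_\phi\phi\phi^T=\mathsf CS=R+r\overline D+r^2\,\overline D\,\overline R\,\overline D .
$$
Let $\tilde\phi(x)=d_x^{1/2}\phi(x)$. By \eqref{eq:local} and $\eta\le K^{-1/2}$, both $\E_\phi\tilde\phi(x)\tilde\phi(y)$ and $\E_\phi\tilde\phi(x)\overline{\tilde\phi(y)}$ differ from $\delta_{xy}$ by $\prec K^{-1/2}$. The factors $d_x^{1/2}$ cancel in $T$. By Wick's formula, $M_\pi$ is an average over sites of fixed polynomials in these covariances. It therefore differs by $\prec K^{-1/2}$ from its value for independent standard real Gaussian coordinates. That value is $O(1/N)$: each average in $T$ is then within $O(N^{-1/2})$ of its mean in every $L^p$, and the means cancel by Wick's formula.

Thus $\E\cM(s_1)\le N^{-1/(5m^2)}$ for large $N$. Let $c_m=1/(40m^3)$, and apply Proposition \ref{prop:flow} and \eqref{eq:window} with $K=N^{c_m}$. We obtain
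$$
\E\sum_{|\theta_{a_i}|\le\eta}|T(w_{a_1},\dots,w_{a_m})|^2\le CN^{-7mc_m}.
$$
So all these values of $T$ are at most $N^{-2c_m}$ with the required probability. Finally,
$$
T(w_{a_1},\dots,w_{a_m})=e^{\ii\theta}\avg_x\prod_iy_{a_i}(x)-\E\prod_i\zeta_{a_i}
$$
for some real $\theta$ with $|\theta|\le m\eta$.
\end{proof}

\section{Eigenvalues}

In this section we prove Theorem \ref{thm:phases}(i), along an arbitrary sequence of admissible matrices. Let $x_a=N\theta_a/2\pi$. By rotation invariance, for any $f\ge0$ and any site $x$,
\begin{equation}\label{eq:intensity}
\E\sum_af(\theta_a)|u_a(x)|^2=\int_{-\pi}^\pi f(\theta)\frac{\rd\theta}{2\pi}.
\end{equation}
In particular the points $x_a$ have unit intensity. It follows that $\sum_ax_a^{-2}$ and $(\log N)^{-1}\sum_a|x_a|^{-1}$ are tight.

We use three classical facts \cite{Meh}. The circular orthogonal ensemble $\mathrm{COE}(\ell)$ is the unique law on symmetric unitary $\ell\times\ell$ matrices that is invariant under $V\mapsto GVG^T$ for all $G\in\mathrm U(\ell)$. Its eigenphases, multiplied by $\ell/2\pi$, converge to $\Sine$. The process $\Sine$ is ergodic under translations, because its correlation functions are Pfaffians of a kernel which vanishes at infinity.

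\subsection{The scattering matrix}

Fix $\ell\ge1$. Choose sites $k_1,\dots,k_\ell$ uniformly and independently, and choose the square roots $d_{k_i}^{1/2}$ with independent random signs. Let $z_a=(y_a(k_i))_{i\le\ell}\in\R^\ell$, and
$$
X=\frac1N\sum_a\cot(\theta_a/2)\,z_az_a^T,\qquad V=(X+\ii)(X-\ii)^{-1}.
$$
The matrix $V$ is symmetric and unitary.

The sites are distinct with probability $1-O(1/N)$. In that case call $J$ the set that they form, and let $\Omega=\diag(d_{k_i}^{1/2})$. Then $\ii\Omega^{-1}X\Omega$ is the compression to $J$ of $2(1-U)^{-1}-1$. By the Schur complement formula, the compression of $(1-U)^{-1}$ is $(1-\mathcal S\Omega^2)^{-1}$, where
$$
\mathcal S=S_{JJ}+S_{JJ^c}D_{J^c}(1-S_{J^cJ^c}D_{J^c})^{-1}S_{J^cJ}.
$$
The inverses exist almost surely. Hence $V=\Omega\mathcal S\Omega$. The entries of $\Omega$ are uniform and independent of each other and of $\mathcal S$. Therefore
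\begin{equation}\label{eq:phaseinv}
\text{every limit law of $V$ is invariant under $V\mapsto GVG$, for all diagonal unitary $G$.}
\end{equation}

We now compare $X$ with a Gaussian model. Let $\delta=\delta_N\to0$ and $\eta=N^{-1+\delta/2}$. We take the convergence so slow that $N^\delta\to\infty$ and, by \eqref{eq:local}, $\max|R_{xy}|\to0$ in probability. Define
$$
h(\theta)=\cot(\theta/2)-\Im\frac{1+re^{\ii\theta}}{1-re^{\ii\theta}}=\cot(\theta/2)\frac{(1-r)^2}{|1-re^{\ii\theta}|^2},\qquad h_a=\frac{h(\theta_a)}N .
$$
Then $|h_a|\le1/(\pi|x_a|)$ and $|h(\theta)|\le C\eta^2/|\theta|^3$. Also $h_a=(1+o(1))/(\pi x_a)$ for bounded $x_a$. Let $I=\{a:|\theta_a|\le N^{-1+\delta}\}$, and let $(\zeta_a)$ be independent standard Gaussian vectors in $\R^\ell$, independent of $D$. Set
$$
X'=\sum_{a\in I}h_a\zeta_a\zeta_a^T,\qquad\mu=\sum_{a\in I}h_a .
$$

\begin{lemma}\label{lem:coe}
As $N\to\infty$, both $V$ and $V'=(X'+\ii)(X'-\ii)^{-1}$ converge in law to $\mathrm{COE}(\ell)$. The sequence $\mu$ is tight.
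\end{lemma}

\begin{proof}
The entries of $X-\sum_ah_az_az_a^T$ are, up to phases, entries of $rRD-(rRD)^*$. So they tend to zero in probability. By \eqref{eq:intensity}, the terms with $a\notin I$ contribute $O(N^{-\delta})$ in $L^1$. Hence
$$
X=\mu+Y+o(1)\quad\text{in probability,}\qquad Y=\sum_{a\in I}h_a(z_az_a^T-1).
$$
Let $Y'=X'-\mu$. Given $D$, the rows $(z_a(i))_a$ are independent for different $i$. Their odd moments vanish because of the random signs. Their even moments are given by Proposition \ref{prop:gauss}, since $\delta\le c_m$ for large $N$. As $(\log N)^{-1}\sum|h_a|$ is tight, each conditional joint moment of the entries of $Y$ differs from that of $Y'$ by a quantity which tends to zero in probability.

The sum $\sum h_a^2$ is tight, and on events where it is bounded the entries of $Y'$ have uniform exponential tails. By the method of moments, the bounded Lipschitz distance between the conditional laws of $Y$ and $Y'$ tends to zero in probability. The Cayley transform of $\mu+Y$ is Lipschitz in $Y$, uniformly in $\mu$. So $V$ and $V'$ have the same limit laws.

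The law of $V'$ is invariant under conjugation by $\mathrm O(\ell)$. Together with the diagonal unitary matrices, this group generates $\mathrm U(\ell)$. By \eqref{eq:phaseinv}, every limit law is $\mathrm{COE}(\ell)$. This ensemble almost surely has no eigenvalue $1$, so $X'$ converges in law. Since $Y'$ is tight, so is $\mu$.
\end{proof}

\subsection{The sine process}

\begin{proposition}\label{prop:sine}
The configuration $\Xi_0(U)$ converges in law to $\Sine$.
\end{proposition}

\begin{proof}
It suffices to prove that $\sum_af(x_a)$ converges in law to the corresponding sum for $\Sine$, for all $f\in C_c(\R)$. Both processes have unit intensity, so we may assume that $f\in C_c^\infty(\R\setminus\{0\})$. Let $\tilde f(y)=f(1/(\pi y))$, which is in the same class.

An eigenvalue $e^{\ii\theta}$ of $V'$ corresponds to the eigenvalue $\cot(\theta/2)$ of $X'$. By Lemma \ref{lem:coe}, as $N\to\infty$ and then $\ell\to\infty$, $\tr\tilde f(X'/\ell)$ converges in law to the sum of $f$ over $\Sine$. It remains to show that, in the same order of limits,
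\begin{equation}\label{eq:goal}
\tr\tilde f(X'/\ell)-\sum_af(x_a)\to0\qquad\text{in probability.}
\end{equation}

Fix a large $\rho$, with $f$ supported in $(-\rho,\rho)$. Let
$$
X_\rho=\frac1\ell\sum_{|x_a|\le\rho}h_a\zeta_a\zeta_a^T,\qquad\mu_\rho=\mu-\sum_{|x_a|\le\rho}h_a .
$$
Given $D$,
$$
\E_\zeta\|X'/\ell-X_\rho\|_\HS^2\le\frac{\mu_\rho^2}\ell+2\sum_{|x_a|>\rho}h_a^2 .
$$
The variable $\mu_\rho$ is tight and does not depend on $\ell$. The last sum has expectation $O(1/\rho)$.

The number of terms in $X_\rho$ is tight, and as $\ell\to\infty$ the vectors $\zeta_a/\sqrt\ell$ become orthonormal. So there is a symmetric matrix $\hat X$, whose nonzero eigenvalues are the $h_a$ with $|x_a|\le\rho$, such that $\|X_\rho-\hat X\|_\HS\to0$ in probability. Its norm $\|\hat X\|_\HS$ is tight, uniformly in $\rho$ and $\ell$. Moreover $\tr\tilde f(\hat X)-\sum_af(x_a)\to0$ in probability as $N\to\infty$.

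Since $\tilde f$ vanishes near $0$, we have $|\tilde f(y)-\tilde f(y')|\le C|y-y'|(|y|+|y'|)$. By the Hoffman--Wielandt inequality,
$$
|\tr\tilde f(X'/\ell)-\tr\tilde f(\hat X)|\le C\|X'/\ell-\hat X\|_\HS\big(\|X'/\ell\|_\HS+\|\hat X\|_\HS\big).
$$
Letting $N$, $\ell$ and $\rho$ tend to infinity in this order proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phases}(i)]
We first bound the number $\mathsf n$ of eigenvalues in an arc $I$ of length $2\pi\rho/N$, by the argument of \cite{CGK}. Let $\mathsf n_x$ be this number when $d_x$ is replaced by $1$. By rank one interlacing, $|\mathsf n-\mathsf n_x|\le1$. For $|z|<1$, the entry $((1-zU)^{-1})_{xx}$ is holomorphic in $d_x$ and equals $1$ at $d_x=0$. So the spectral measure of $e_x$, averaged over $d_x$ alone, is uniform. Therefore
$$
(j+2)\P(\mathsf n\ge j+2)\le\sum_x\E\Big[\langle e_x,\mathbf 1_I(U)e_x\rangle\mathbf 1_{\mathsf n_x\ge j+1}\Big]\le\rho\,\P(\mathsf n\ge j).
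$$
All moments of $\mathsf n$ are thus bounded in terms of $\rho$. With Proposition \ref{prop:sine}, this gives $\E F(\Xi_0(U))\to\E F(\Sine)$ for every local statistic $F$.

Let $F_\rho(\Xi)=\rho^{-1}\int_0^\rho F(\Xi-x)\,\rd x$ and $\mathfrak m=\E F(\Sine)$. Then $\overline{F_\rho}=\overline F$, and $|F_\rho-\mathfrak m|$ is a local statistic. By rotation invariance,
$$
\limsup_{N\to\infty}\E|\overline F(U)-\mathfrak m|\le\lim_{N\to\infty}\E|F_\rho(\Xi_0(U))-\mathfrak m|=\E|F_\rho(\Sine)-\mathfrak m| .
$$
The right side tends to zero as $\rho\to\infty$, by the ergodic theorem.
\end{proof}

\section{Proof of the Main Results}

\subsection{Overlap of two arbitrary bases}

We begin with two facts about a single site.

\begin{lemma}\label{lem:site}
Let $q\ge3$, let $u$ be Haar distributed on $\mathrm O(q)$, and let $p(u)=\tr(Au)$ with $A$ real. Then
\begin{enumerate}
\item[(a)] $\E p^2=\|A\|_\HS^2/q$, and $\|p\|_{2k}\le\sqrt{6k}\,\|p\|_2$ for all integers $k\ge1$;
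\item[(b)] $\P(p^2<t\,\E p^2)\le C_qt^{1/4}$ for all $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The variance follows from $\E u_{ij}u_{kl}=\delta_{ik}\delta_{jl}/q$. For the moments we compare with a Gaussian matrix, as in \cite{MP}. Let $G$ have independent standard Gaussian entries. In the polar decomposition $G=u|G|$, the factor $u$ is Haar distributed and independent of $|G|$. So $\E[G\mid u]=\kappa u$ with $\kappa=\E\tr|G|/q$. We have $\E\tr|G|^2=q^2$ and $\E\tr|G|^4\le3q^3$, so H\"older's inequality gives $\kappa^2\ge q/3$. By Jensen's inequality, $\|p\|_{2k}\le\kappa^{-1}\sqrt{2k}\,\|A\|_\HS$.

(b) Normalize $\|A\|_\HS=1$ and fix $u_0$. We claim that, for some antisymmetric $Y$, the first or second derivative of $t\mapsto p(u_0e^{tY})$ at $0$ is nonzero. Otherwise $\tr(Au_0Y)=\tr(Au_0Y^2)=0$ for all such $Y$. The first condition makes $Au_0$ symmetric. The second says that any two of its eigenvalues sum to zero. For $q\ge3$ this forces $A=0$, a contradiction.

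The nonzero derivative stays bounded below in a neighbourhood of $(A,u_0)$. On an interval where $|f'|\ge c$ or $|f''|\ge c$, the set $\{|f|\le\lambda\}$ has measure $O(\sqrt\lambda)$ for $\lambda\le1$. Fubini's theorem and compactness give $\P(|p|\le\lambda)\le C_q\sqrt\lambda$, which implies (b).
\end{proof}

\begin{proposition}\label{prop:overlap}
There are absolute constants $q_0$ and $c>0$ such that the following holds for fixed $q\ge q_0$ and large $n$. Let $(\psi_a)$ and $(\psi'_b)$ be any real orthonormal bases of $(\C^q)^{\otimes n}$. Let $u$ be as in Theorem \ref{thm:general}, and $O_{ab}=\langle\psi_a,u\psi_b'\rangle$. Then, with probability at least $1-\cN^{-c}$, the matrix
$$
S=\begin{pmatrix}0&O\\O^T&0\end{pmatrix}
$$
of size $N=2\cN$ is admissible.
\end{proposition}

\begin{proof}
The matrix $S$ is real, symmetric and orthogonal. Let $\e'=\e/20$, $k=6/\e'$ and $q_0=(6k)^{2/\e'}$.

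{\it First step: flatness.} The entry $O_{ab}$ is linear in each $u_j$, and $\E O_{ab}^2=1/\cN$. We apply Lemma \ref{lem:site}(a) at one site after another, exchanging norms by Minkowski's integral inequality. This gives $\E O_{ab}^{2k}\le(6k)^{kn}\cN^{-k}\le\cN^{-k+3}$. By Markov's inequality and a union bound, with probability at least $1-\cN^{-1}$,
\begin{equation}\label{eq:flat}
\max_{a,b}O_{ab}^2\le\cN^{-1+\e'}.
\end{equation}

{\it Second step: averaging over one site.} Let $\E_j$ denote the expectation over $u_j$ alone, and set
$$
P^j_{ab}=\E_jO_{ab}^2,\qquad t=\cN^{-8\e'},\qquad\mathcal E_j=\sum_{a,b}P^j_{ab}\,\mathbf 1(O_{ab}^2<tP^j_{ab}).
$$
We have $\sum_{a,b}P^j_{ab}=\cN$, so Lemma \ref{lem:site}(b) gives $\E\mathcal E_j\le C_q\cN^{1-2\e'}$. With probability at least $1-Cn^2\cN^{-\e'}$,
\begin{equation}\label{eq:bad}
\max_j\mathcal E_j\le\frac{\cN^{1-\e'}}{32n}.
\end{equation}

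{\it Third step: expansion.} Assume \eqref{eq:flat} and \eqref{eq:bad}. A set of states of the chain $(S_{xy}^2)$ consists of a set $I$ of indices $a$ and a set $J$ of indices $b$. Suppose that its size $v=|I|+|J|$ is at most $\cN$. Let $\Pi_I$ and $\Pi'_J$ be the projections on the spans of the corresponding basis vectors. The flow out of the set is
$$
\mathcal F=\sum_{a\in I,\,b\notin J}O_{ab}^2+\sum_{a\notin I,\,b\in J}O_{ab}^2=v-2\sum_{a\in I,\,b\in J}O_{ab}^2=\|\Pi_I-u\Pi'_Ju^T\|_\HS^2 .
$$
If $v\le\cN^{1-\e'}$, then \eqref{eq:flat} gives $\mathcal F\ge v/2$. If $|I|\notin[v/4,3v/4]$, then $\mathcal F\ge\big||I|-|J|\big|\ge v/2$.

Consider the remaining case. The operator $\E_j[u\Pi'_Ju^T]$ acts trivially on site $j$. By Jensen's inequality, $\E_j\mathcal F$ is at least the squared distance from $\Pi_I$ to the space of such operators. Expand $\Pi_I$ in an orthogonal basis of tensor products, with the identity as one of the basis elements at each site. Each non-scalar basis element acts nontrivially on some site. Hence
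$$
\sum_j\E_j\mathcal F\ge\Big\|\Pi_I-\frac{|I|}\cN\Big\|_\HS^2=|I|\Big(1-\frac{|I|}\cN\Big)\ge\frac v{16}.
$$
Choose $j$ with $\E_j\mathcal F\ge v/(16n)$. By the definition of $\mathcal E_j$, by \eqref{eq:bad}, and since $v>\cN^{1-\e'}$,
$$
\mathcal F\ge t(\E_j\mathcal F-\mathcal E_j)\ge\frac{tv}{32n}.
$$
So the conductance of the chain is at least $t/(32n)$. By Cheeger's inequality \cite{JS}, its second eigenvalue is at most $1-\frac12(t/32n)^2$. For large $n$, this bound and \eqref{eq:flat} imply the two conditions of Definition \ref{def:adm}.
\end{proof}

\subsection{Rational independence of the spectrum}

Let $\mathcal V_n$ be the space of sums $\sum_{j<n}h_j$, with $h_j$ real symmetric and acting on the sites $j,j+1$. Statements that generic chains have no degenerate levels or gaps appear in \cite{KLW,HH}. We need the absence of all rational relations.

\begin{proposition}\label{prop:indep}
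Let $q\ge3$ and $n\ge2$. For almost every $H\in\mathcal V_n$, the $q^n$ eigenvalues of $H$ are linearly independent over $\mathbb Q$.
\end{proposition}

\begin{proof}
Near a point with simple spectrum, the eigenvalues are analytic functions of $H$. It suffices to find one such point at which their germs are linearly independent over $\C$. Indeed, the discriminant is then a nonzero polynomial. The complement of its zero set in the complexification of $\mathcal V_n$ is connected, so by analytic continuation the germs are independent at each of its points. Each rational relation then holds only on a null set.

For $n=2$, $\mathcal V_2$ contains all real symmetric matrices and the claim is clear. Let $n\ge3$. By induction, choose $H_-=\sum_{j\le n-2}h_j\in\mathcal V_{n-1}$ with rationally independent eigenvalues $\lambda_a$. The differences $\lambda_a-\lambda_b$, $a\ne b$, are then nonzero and distinct. We also require that, for each $j$, the partial traces $\tr_{j+1}(h_jV)$ generate the full matrix algebra at site $j$, as $V$ ranges over traceless real symmetric matrices at site $j+1$. This holds for almost every $h_j$: it is a Zariski open condition, and two real symmetric matrices suffice to generate the algebra.

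Join $a\ne b$ if $V_{ab}\ne0$ for some real symmetric $V$ acting on site $n-1$, where matrix elements are taken in a real eigenbasis of $H_-$. We claim that this graph is connected. Let $Y$ be the spectral projection of $H_-$ associated with a connected component. It commutes with all such $V$, so it acts trivially on site $n-1$. Suppose that $Y$ acts trivially on the sites larger than $j$. Multiply $[Y,H_-]=0$ by a traceless $V$ at site $j+1$ and take the partial trace over those sites. Only $h_j$ contributes, and we get $[Y,\tr_{j+1}(h_jV)]=0$. So $Y$ acts trivially on site $j$. By descending induction $Y$ is scalar, which proves the claim.

Let $H_0=H_-\otimes1+1\otimes\diag(\mu_1,\dots,\mu_q)$, with the $\mu_i$ chosen so that its spectrum is simple. Suppose that $\sum_{a,i}c_{a,i}\lambda_{a,i}(H)=0$ near $H_0$, where $\lambda_{a,i}(H_0)=\lambda_a+\mu_i$. Perturb $H_0$ by $t\,V\otimes(e_ie_j^T+e_je_i^T)$, with $i\ne j$ and $V$ as above. The coefficient of $t^2$ in the relation is
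$$
\sum_{a,b}\frac{(c_{a,i}-c_{b,j})V_{ab}^2}{\lambda_a-\lambda_b+\mu_i-\mu_j}=0 .
$$
This holds for an open set of values of $\mu_i-\mu_j$, so all residues vanish. Thus $c_{a,i}=c_{b,j}$ whenever $a$ and $b$ are joined and $i\ne j$. Since $q\ge3$ and the graph is connected, all the coefficients are equal. The relation is then a multiple of $\tr H=0$, so it is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

Let $(\psi_a)$ and $(\psi'_b)$ be real eigenbases of $H$ and $H'$, with eigenvalues $\lambda_a$ and $\lambda'_b$. Take $u$ such that the matrix $S$ of Proposition \ref{prop:overlap} is admissible. For a diagonal unitary matrix $D=\diag(D_1,D_2)$ of size $2\cN$, let
$$
U(D)=OD_2O^TD_1 ,
$$
regarded as an operator on the chain through the basis $(\psi_a)$. Then $U_\tau=U(D_\tau)$, where $D_\tau$ has entries $e^{-\ii\tau\lambda_a}$ and $e^{-\ii\tau\lambda'_b}$.

If $U(D)\psi=\lambda^2\psi$ and $\|\psi\|=1$, then $2^{-1/2}(\psi,\lambda^{-1}O^TD_1\psi)$ is a unit eigenvector of $SD$ with eigenvalue $\lambda$. So the eigenvalues of $SD$ are the two square roots of those of $U(D)$. It follows that $\Xi_E(SD)=\Xi_{2E}(U(D))$, and $\overline F(SD)=\overline F(U(D))$.

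Let $\mathcal B_1$ be the set of $D$ with $|\overline F(U(D))-\E F(\Sine)|\ge\kappa$. Let $\mathcal B_2$ be the set of $D$ for which $U(D)$ does not thermalize. Both are closed subsets of the torus. By Theorem \ref{thm:phases}(i), the Haar measure of $\mathcal B_1$ is $o(1)$.

For $\mathcal B_2$, fix $J$ with $d=q^{|J|}\le\cN^{1/10}$. Choose an orthogonal basis of operators on $J$ consisting of the identity and $d^2-1$ traceless unitaries $A$. We apply Theorem \ref{thm:phases}(ii) to each $A\oplus0$, for all $J$; there are at most $\cN^2$ such matrices. Outside a set of Haar measure $\cN^{-1}$, every unit eigenvector of $U(D)$ satisfies $|\langle\psi,A\psi\rangle|<2\cN^{-1/5}$ for all of them. Then
$$
\|\rho_J(\psi)-d^{-1}\|_1^2\le d\,\|\rho_J(\psi)-d^{-1}\|_\HS^2=\sum_A|\langle\psi,A\psi\rangle|^2<4d^2\cN^{-2/5}\le4\cN^{-1/5},
$$
which is \eqref{eq:thermal}. So $\mathcal B_2$ has Haar measure at most $\cN^{-1}$.

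By rational independence and Weyl's theorem, the flow $\tau\mapsto D_\tau$ is equidistributed in the torus. The upper density of its visits to a closed set is at most the Haar measure of that set. This concludes the proof. \qed

\subsection{Proof of Theorems \ref{thm:levels} and \ref{thm:eth}}

The law of a random chain has a density on $\mathcal V_n$. By Proposition \ref{prop:indep}, each nontrivial rational combination of its ordered eigenvalues is almost surely nonzero. By scaling, the law of this combination has no atom. Since $H$ and $H'$ are independent, their $2\cN$ eigenvalues are almost surely rationally independent.

The pair $(H,H')$ has the same law as $(H,uH'u^T)$. By Proposition \ref{prop:overlap}, the matrix $S$ formed from the eigenbases of $H$ and $H'$ is admissible with probability at least $1-\cN^{-c}$.

Write $(H,H')=\varrho\,(\hat H,\hat H')$ in polar coordinates for the Gaussian couplings. The radius $\varrho$ has a density and is independent of the direction, while $S$, $\mathcal B_1$ and $\mathcal B_2$ depend only on the direction. Given the direction, a nontrivial Fourier coefficient of the law of $D_\tau$ has the form $\E e^{\ii\tau\varrho\omega}$ with $\omega\ne0$. It tends to zero as $\tau\to\infty$, by the Riemann--Lebesgue lemma. So the conditional law of $D_\tau$ converges weakly to Haar measure.

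The sets $\mathcal B_i$ are closed. By the portmanteau theorem and Fatou's lemma,
$$
\limsup_{\tau\to\infty}\P(D_\tau\in\mathcal B_1)\le\cN^{-c}+o(1),\qquad\limsup_{\tau\to\infty}\P(D_\tau\in\mathcal B_2)\le\cN^{-c}+\cN^{-1}.
$$
After decreasing $c$, these are the two theorems. \qed

\end{document}
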